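\documentclass{amsart}
\usepackage{amsthm,amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pos}[1]{\langle #1\rangle}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Scal}{Scal}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[A birational obstruction in dimension three]{A Rationally Connected Threefold with No K\"ahler Model of Semi-positive Holomorphic Sectional Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

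\begin{abstract}
A compact K\"ahler surface carries a K\"ahler metric of positive holomorphic sectional curvature if and only if it is rationally connected. We show that in dimension three this fails even up to birational equivalence: there is an explicit fibration over $\PP^1$ in del Pezzo surfaces, no smooth model of which carries a K\"ahler metric of semi-positive holomorphic sectional curvature. The proof rests on an inequality that limits how singular the fibers of a semi-positively curved fibration can be.
\end{abstract}

\maketitle

\section{Introduction}
Positive holomorphic sectional curvature is closely tied to rational curves. Heier-Wong \cite{HW} in the projective case, and Yang \cite{Yang} in general, proved that a compact K\"ahler manifold with this property is rationally connected. For surfaces, Hitchin \cite{Hitchin} had shown rationality and had constructed such metrics on the Hirzebruch surfaces. Recently, Zhang \cite{Zhang} constructed them on all rational surfaces, which settles Yau's Problem 67 in \cite{Yau} in dimension two. He points out that from dimension three on, it is unclear where the curvature condition lies between rationality and rational connectedness.

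Fibrations are a natural test. By Graber-Harris-Starr \cite{GHS}, a fibration whose base and general fiber are rationally connected has a rationally connected total space, whatever its singular fibers are. Chaturvedi-Heier \cite{CH} proved the analogous statement for Hermitian metrics of positive holomorphic sectional curvature when the map is a submersion, and asked what happens in the presence of singular fibers. A K\"ahler version for submersions is due to Magn\'usson \cite{Mag}.

A given smooth model can be obstructed by its total scalar curvature. Sha-Wang \cite{SW} found uniruled manifolds on which this quantity is negative for all K\"ahler metrics, and a rational threefold of this kind has been announced by Lee \cite{Lee}. However, a rational threefold is birational to $\PP^3$, and every Mori fiber space has polarizations of positive anticanonical degree. So these results leave open whether each rationally connected threefold has \emph{some} positively curved model. Our main result says that it need not.

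\begin{theorem}\label{mthm}
Let $p(t)$ be a polynomial with simple roots whose degree $\ell$ is a multiple of $6$ and at least $10^{21}$. Let $X$ be a projective model of the threefold
\[p(t)\,w^2=z^3+z+p(t)^2y^6 .\]
Then $X$ is rationally connected, but no compact complex manifold bimeromorphic to $X$ carries a K\"ahler metric of semi-positive holomorphic sectional curvature.
\end{theorem}

By Zhang's theorem, three is the lowest possible dimension. The coordinate $t$ fibers $X$ over $\PP^1$ in del Pezzo surfaces of degree one. Thus the base and the general fiber both carry K\"ahler metrics of positive holomorphic sectional curvature, and the K\"ahler analog of the Graber-Harris-Starr theorem fails even if the total space may be modified at will.

The obstruction is the following inequality, valid in all dimensions. Here $\pos{\cdot}$ is the positive intersection product, and $d(\omega)$ is the integral of the negative part of the holomorphic sectional curvature (see Section \ref{sec_def}). In particular, $d(\omega)=0$ in the semi-positive case.

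\begin{theorem}\label{ineq}
Let $Y$ be a projective manifold of dimension $n\ge2$, and let $\pi:Y\to\PP^1$ be a surjective morphism whose fibers have simple normal crossing support. Let $F$ be a fiber, $R$ the ramification divisor, $N=2F-R$ and $K=K_Y+N$. Let $L$ be an ample $\QQ$-divisor and $\omega\in c_1(L)$ a K\"ahler metric. Then every effective divisor $G$ with real coefficients that is supported in fibers satisfies
\[\int_0^1K\cdot\big(L^{n-1}-\pos{(L-\lambda G)^{n-1}}\big)\,d\lambda\ \le\ N\cdot L^{n-1}+n\,d(\omega).\]
\end{theorem}

When $d(\omega)=0$, the right hand side is at most twice the volume of a fiber, however large the base is. The threefold $X$ has $\ell$ special fibers. In any model, each of them is either largely non-reduced, which lowers the right hand side, or far from log canonical, which raises the left hand side for suitable $G$.

\begin{remark}
Several ingredients come from elsewhere. Lemma \ref{horizontal} is a variant of the integral formula of Zhang-Zhang \cite{ZZ}. Lemma \ref{convex} is a relative version of the convexity of the K-energy due to Chen \cite{Chen} and Berman-Berndtsson \cite{BB}. Controlling canonical degrees of Fujita approximations is a problem raised by Li \cite{Li}, and improving test configurations by the minimal model program goes back to Li-Xu \cite{LX}. Lemma \ref{lct} refines a computation of Cheltsov \cite{Che}, and Lemma \ref{NF} is in the spirit of the Noether-Fano method for del Pezzo fibrations \cite{Pu}.
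\end{remark}

Section \ref{sec_def} fixes notation. Section \ref{sec_ineq} contains the proof of Theorem \ref{ineq}. Section \ref{sec_dP} gives three lemmas on the models of $X$, and Section \ref{sec_proof} proves Theorem \ref{mthm}. Section \ref{sec_rem} discusses what remains open.

\section{Basic definitions}\label{sec_def}
We write $dd^c=\frac{\sqrt{-1}}{2\pi}\partial\bar\partial$ and $\omega=\frac{\sqrt{-1}}{2\pi}\sum g_{i\bar j}dz_i\wedge d\bar z_j$. We put $\Delta=\tr_\omega dd^c$ and $\Scal=-\Delta\log\det g$. For a K\"ahler metric on a compact $n$-fold, let
\[\kappa=\max\Big(0,\,-\min_{|e|=1}R_{e\bar ee\bar e}\Big),\qquad d(\omega)=\int\kappa\,\omega^n .\]
Berger's averaging formula gives $\Scal\ge-\frac{n(n+1)}2\kappa$.

Let $D$ be a big real divisor class on a projective $n$-fold. We use the following facts from \cite{BFJ} and \cite{ELMNP}. For classes that are not big we set $\pos{D^{n-1}}=0$.
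\begin{enumerate}
\item[(V1)] On the big cone, $\vol$ is of class $C^1$ with differential $n\pos{D^{n-1}}$, and $\vol^{1/n}$ is concave. The class $\pos{D^{n-1}}$ equals $D^{n-1}$ for nef $D$. It commutes with generically finite pull-back and is unchanged if an effective exceptional divisor is added to the pull-back.
\item[(V2)] For a prime divisor $Q$, the number $\pos{D^{n-1}}\cdot Q$ is the restricted volume of $D$ on $Q$. It vanishes exactly when $Q$ lies in the augmented base locus. It does not decrease if an effective divisor not containing $Q$ is added to $D$. Its $(n-1)$-st root is concave in $D$ where it is positive.
\item[(V3)] For rational $D$, let $A_m$ be $\frac1m$ times the moving part of $|mD|$ on a resolution. As $m$ becomes large and divisible, $A_m^n\to\vol(D)$ and the push-forward of $A_m^{n-1}$ tends to $\pos{D^{n-1}}$. If $\pos{D^{n-1}}\cdot Q>0$, then $A_m^{n-1}\cdot\tilde Q\to\pos{D^{n-1}}\cdot Q$ for the strict transform $\tilde Q$.
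\end{enumerate}
For a fibration over a curve with general fiber $F$, these facts imply:
\begin{enumerate}
\item[(V4)] If $\pos{D^{n-1}}\cdot F=\vol(D|_F)$ and $Q$ is a component of a fiber, then $\pos{(D+bF)^{n-1}}\cdot Q$ is independent of $b\ge0$.
\end{enumerate}
Indeed, these numbers are non-decreasing in $b$, and their sum over a fiber, with multiplicities, is at most $\vol(D|_F)$.

For singularities of pairs and adjunction we follow \cite{KM}. We abbreviate log canonical as lc and simple normal crossing as snc.

\section{Two lemmas and the proof of Theorem \ref{ineq}}\label{sec_ineq}
We keep the notation of Theorem \ref{ineq}. Dividing $d\pi$ by the equation of $R$ gives a section $\alpha$ of $\Omega^1_Y\otimes N$ that vanishes only in codimension at least two. The local functions $\psi=\log\det g+\log|\alpha|^2$ are weights of a singular metric on $K$.

Away from the singular fibers, write $\Delta=\Delta_V+\Delta_H$, where $\Delta_V$ is the Laplacian of the fibers. For a local coordinate $t$ on $\PP^1$, put
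\[u=\log|dt|^2,\qquad \nu=\Delta_Hu+|\partial_Vu|^2 .\]
The function $\nu$ does not depend on the choice of $t$.

\begin{lemma}\label{horizontal}
We have $\nu\ge-\kappa$ and $\int\nu\,\omega^n=nN\cdot L^{n-1}$. For every smooth function $h$,
\[n\int_Yh\,dd^c\psi\wedge\omega^{n-1}+\int_Y\Delta_Vh\;\omega^n=\int_Yh\,(\nu-\Scal)\,\omega^n .\]
\end{lemma}

\begin{proof}
Let $e$ be a unit vector orthogonal to the fiber. Since $dt$ is holomorphic, the Bochner formula gives $\Delta_Hu\ge R_{e\bar ee\bar e}\ge-\kappa$.

The current $dd^c\log|\alpha|^2$ represents $c_1(N)$ and equals $dd^cu$ off the singular fibers. It has $L^1$ coefficients, because $\log|\alpha|^2$ is quasi-plurisubharmonic and is smooth outside codimension two. Hence $\int\Delta u\,\omega^n=nN\cdot L^{n-1}$.

Next, $\omega^n=n\,e^{-u}dd^c|t|^2\wedge\omega^{n-1}$. Integrating by parts on each smooth fiber, we find
\[\int\Delta_Vh\;\omega^n=\int h\,\big(|\partial_Vu|^2-\Delta_Vu\big)\,\omega^n .\]
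The case $h=1$ shows that $|\partial_Vu|^2$ is integrable and that $\int\nu\,\omega^n=\int\Delta u\,\omega^n$. The last formula follows because $\Delta\psi=\Delta u-\Scal$.
\end{proof}

Let $\tau$ be the coordinate on a second copy of $\PP^1$. A \emph{degeneration} is a projective birational morphism $\cW\to Y\times\PP^1$ from a smooth variety which is an isomorphism over $\tau\ne0$. Let $q:\cW\to Y$ be the projection and let $Y_0,Y_\infty$ be the fibers of $\cW$ over $\tau=0,\infty$. Fix $c+2\ge2$ fibers of $\pi$ that include the singular ones. Let $\Sigma$ be the reduced divisor on $\cW$ supported on their preimages and on $Y_0\cup Y_\infty$. We require $\Sigma$ to be snc, and we put
\[K^\sharp=K_\cW+\Sigma-cF .\]
Then $K^\sharp-q^*K$ is effective, exceptional and supported in $Y_0$. Pulling back the logarithmic $2$-form from $\PP^1\times\PP^1$ gives a section of $\Omega^2_\cW(\log\Sigma)\otimes\OO(cF)$, hence a section $\xi$ of $\Lambda^{n-1}T_\cW\otimes K^\sharp$. It spans the top exterior power of the tangent bundle of the fibers of $(\pi,\tau)$. Over $\tau\ne0$, it corresponds to $\alpha$.

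\begin{lemma}\label{convex}
Let $\cN=q^*L-\cE$ be a $\QQ$-divisor on a degeneration which is nef over $\PP^1$, with $0\le\cE\le Y_0$. Then
\[K^\sharp\cdot\cN^n\ge-nN\cdot L^{n-1}-n^2d(\omega).\]
\end{lemma}

\begin{proof}
After a small perturbation, $\cN$ is relatively ample and all coefficients of $Y_0-\cE$ along $Y_0$ are positive. Let $\cW_1=\{|\tau|\le1\}$ and $r=\log|\tau|^2$, and fix $\eta>0$.

\emph{Step 1: a sequence of metrics.} There is a K\"ahler form on $\cW_1$ in the class $\cN$. For $\tau\neq0$ it equals $\omega+dd^c\Phi$, where $\Phi$ has logarithmic poles along $\cE$. Let $\Phi_0$ be a regularized maximum of $\Phi-C$ and $r+\eta(|\tau|^2-1)$, with $C$ large. It equals the first function near $Y_0$ and the second near the boundary. So $\Omega_0=\omega+dd^c\Phi_0$ extends to a K\"ahler form on $\cW_1$.

Choose $\Lambda>0$ with $\Ric\Omega_0\le\Lambda\Omega_0$. Put $v_0=0$, and for $0<\epsilon<1$ solve successively
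\[\Omega_k=\Omega_0+dd^cv_k>0,\qquad\Omega_k^{n+1}=\epsilon\,e^{-\Lambda v_{k-1}}\Omega_0^{n+1},\qquad v_k|_{\partial\cW_1}=0 .\]
On a compact K\"ahler manifold with boundary, this Dirichlet problem has a smooth solution, lying above any given subsolution, as soon as a smooth subsolution exists \cite{Bou}. By induction, $0$ is a subsolution and $v_k\ge0$. By construction,
\[\Ric\Omega_k\le\Lambda\Omega_{k-1},\qquad\int\Omega_k^{n+1}\le\epsilon\int\Omega_0^{n+1}.\]

Let $\Phi_k=\Phi_0+v_k$ and $h_k=\partial_r\Phi_k$ on the boundary $Y\times S^1$. On each punctured disk $\{y\}\times\{0<|\tau|\le1\}$, the function $\Phi_k$ is subharmonic and bounded above, so $\Phi_k\le0$. As $\Phi_k\ge\Phi_0$, we get
\begin{equation}\label{hbound}
0\le h_k\le1+\eta .
\end{equation}
Let $d\vartheta=d^cr$ be the angular measure of mass one. On the boundary,
\begin{equation}\label{bdry}
d^c\Phi_k=h_k\,d\vartheta,\qquad\Omega_k=\omega+dh_k\wedge d\vartheta .
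\end{equation}
By Stokes' theorem,
\[\int\Omega_{k-1}\wedge\Omega_k^n=\int\Omega_k^{n+1}+\iint(h_{k-1}-h_k)\,\omega^n\,d\vartheta .\]
The last terms telescope, so by \eqref{hbound} they cannot stay above a positive constant. We can therefore choose $\epsilon$ and $k$ such that $\Lambda\int\Omega_{k-1}\wedge\Omega_k^n<\eta$. From now on we write $\Omega=\Omega_k$ and $h=h_k$.

\emph{Step 2: the interior estimate.} Choose a smooth metric on $K^\sharp$ which is pulled back from $K$ outside a small neighborhood of $Y_0$, and let $\theta$ be its curvature. Let $f=\log|\xi|^2$, where the norm is defined by this metric and $\Omega$. Curvature decreases in holomorphic subbundles. So, where $\xi\ne0$, the trace of $\theta+dd^cf$ is at least $-\sum_a\Ric_\Omega(e_a,\bar e_a)$, with $e_a$ a unitary frame of the tangent space to the fiber of $(\pi,\tau)$. This is at least $-\Lambda\tr_\Omega\Omega_{k-1}$. Since $f$ is quasi-plurisubharmonic, its poles contribute non-negatively, and
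\begin{equation}\label{interior}
\int_{\cW_1}(\theta+dd^cf)\wedge\Omega^n\ge-\eta .
\end{equation}

\emph{Step 3: the boundary term.} Compare $\Omega$ with a form in the class $\cN$ that equals $\omega$ away from $Y_0$. By Stokes' theorem and \eqref{bdry},
\[\int_{\cW_1}\theta\wedge\Omega^n=K^\sharp\cdot\cN^n+n\iint h\,\theta\wedge\omega^{n-1}\,d\vartheta .\]
On the boundary, $f$ is independent of $\vartheta$ and $\theta+dd_Y^cf=dd^c\psi$. Up to a fixed factor, $e^f$ is the volume form that $\Omega$ induces on the fibers of $(\pi,\tau)$, so $\partial_rf=\Delta_Vh$ there. Using \eqref{bdry} and integrating by parts on $Y$, we obtain
\[\int_{\cW_1}dd^cf\wedge\Omega^n=\iint\big(\Delta_Vh\;\omega^n+n\,h\,dd_Y^cf\wedge\omega^{n-1}\big)\,d\vartheta .\]
To justify Stokes' theorem here and the estimate \eqref{interior}, replace $f$ by $\log(e^f+\delta)$ and let $\delta\to0$. The function $\partial_rf$ is bounded on the boundary, and Fatou's lemma applies in the interior.

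Adding the two formulas, and using Lemma \ref{horizontal} and \eqref{hbound}, we get
\[-\eta\le K^\sharp\cdot\cN^n+\iint h(\nu-\Scal)\,\omega^n\,d\vartheta\le K^\sharp\cdot\cN^n+(1+\eta)\int\Big(\nu+\kappa+\tfrac{n(n+1)}2\kappa\Big)\omega^n .\]
Since $1+\frac{n(n+1)}2\le n^2$, the lemma follows as $\eta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ineq}]
By continuity and scaling, we may assume that $G$ is integral. Let $\cE_0$ be the exceptional divisor of the normalized blow-up of $Y\times\PP^1$ along the ideal $\OO(-G)+(\tau)$. For a class $M$ near $L$, put $\cL(M)=q^*M+Y_\infty-\cE_0$. Sorting sections by powers of $\tau$ gives
\[g(M):=\vol\cL(M)=(n+1)\int_0^1\vol(M-\lambda G)\,d\lambda .\]
The ideal is monomial, so the blow-up extracts only lc places of the boundary. Thus, on any degeneration dominating it, $K^\sharp-q^*K$ is exceptional over the blow-up.

Fix a small rational $\delta>0$, and put $L'=L-\delta cF$ and $L_\delta=L+\delta K$. The base locus of the large divisible multiples of $\cL(L')$ lies over $\tau=0$. By (V3) and a small perturbation, we find a degeneration $\cW$ and an ample $\QQ$-divisor $A=q^*L'+D'$ on it, with $0\le D'\le Y_0$, that approximates $\cL(L')$ as well as we like. All errors of this approximation can be taken to be $o(\delta)$. Put
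\[A_0=A+\delta cF,\qquad\varphi(x)=\vol(A_0+xK^\sharp).\]
Since $F^2=0$ and $g$ is of class $C^1$,
\[\varphi(0)=A^{n+1}+(n+1)\delta c\,A^n\cdot F=g(L)+o(\delta),\qquad\varphi(\delta)\le g(L_\delta)+o(\delta).\]
Also $\varphi(\delta)\ge(1-C\delta)^{n+1}\varphi(0)$, where $C$ is a constant for which $CL+K$ is ample. The concavity of $\varphi^{1/(n+1)}$ on $[0,\delta]$ now yields
\begin{equation}\label{secant}
\limsup_{\delta\to0}\frac{\varphi'(\delta)}{n+1}\le\frac1{n+1}\frac{d}{dx}\Big|_{x=0}g(L+xK)=n\int_0^1K\cdot\pos{(L-\lambda G)^{n-1}}\,d\lambda .
\end{equation}

The divisor $A_0+\delta K^\sharp=A+\delta(K_\cW+\Sigma)$ has a finitely generated section ring, because $A$ is ample and $\Sigma$ is snc \cite{BCHM}. It is the sum of the semiample divisor $q^*L_\delta$ and an effective divisor in $Y_0$. Hence, on a higher degeneration, it has a semiample positive part $\cP\ge q^*L_\delta$ with fixed part over $\tau=0$. The strict transform of $Y\times\{0\}$ has coefficient at most one in $\cP-q^*L_\delta$. By the negativity lemma, $\cP\equiv q^*L_\delta-\cE+Y_\infty$ with $0\le\cE\le Y_0$.

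The new exceptional divisors have degree zero against $\cP^n$ by (V2). So $\varphi'(\delta)=(n+1)K^\sharp\cdot\cP^n$ on the higher degeneration. Choose K\"ahler metrics $\omega_\delta\in c_1(L_\delta)$ converging smoothly to $\omega$. Lemma \ref{convex} gives
\[\frac{\varphi'(\delta)}{n+1}=nK\cdot L_\delta^{n-1}+K^\sharp\cdot(\cP-Y_\infty)^n\ge n(K-N)\cdot L_\delta^{n-1}-n^2d(\omega_\delta).\]
Letting $\delta\to0$ and comparing with \eqref{secant} proves the theorem.
\end{proof}

\section{Three lemmas on del Pezzo fibrations}\label{sec_dP}
Consider the del Pezzo surface of degree one
\[S=\{w^2=z^3+x^4z+y^6\}\subset\PP(1,1,2,3),\qquad H=-K_S .\]
The members of the pencil $|H|$ are irreducible. The discriminant $4x^{12}+27y^{12}$ has simple roots, so each member is smooth or nodal. With $\zeta=e^{2\pi\sqrt{-1}/3}$, the automorphism
\[\sigma(x,y,z,w)=(x,\zeta y,z,-w)\]
has order six and the following properties.
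\begin{itemize}
\item Its cube is the Bertini involution, so every invariant divisor class is a multiple of $H$.
\item The only invariant members of $|H|$ are $\{x=0\}$ and $\{y=0\}$, and both are smooth elliptic curves.
\item It acts non-trivially on both of them, so it has finitely many fixed points.
\end{itemize}
Fix a smooth curve $\Theta\subset S$ through the fixed points which is transverse to the two invariant members. Throughout, $\eps=10^{-3}$.

\begin{lemma}\label{lct}
Let $B\equiv H$ be an effective $\QQ$-divisor on $S$. Then $(S,B)$ is lc. If $B$ is $\sigma$-invariant, then $(S,B+\eps\Theta)$ is lc, and one of the following holds:
\begin{enumerate}
\item[(a)] $B\ge\frac12D$ for a smooth $D\in|H|$;
\item[(b)] $(S,(1+\eps)B+\eps\Theta)$ is lc.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathrm c(\cdot)$ be the reciprocal of the log canonical threshold. It is homogeneous and subadditive.

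Suppose first that $B=\sum a_iC_i$ contains no member of $|H|$. We claim that $\mathrm c(B)\le\frac{200}{201}$. Intersecting with $|H|$ shows that $B$ has multiplicity at most one everywhere. Moreover $a_i\le\frac12$ for all $i$. This is clear if $H\cdot C_i\ge2$. Otherwise $C_i$ is a $(-1)$-curve meeting its Bertini conjugate three times. If $a'$ is the coefficient of the conjugate, then $3a_i-a'\le1$ and $3a'-a_i\le1$, so again $a_i\le\frac12$.

Assume that $\frac{201}{200}B$ is not lc. Blow up a non-lc point, then a non-lc point of the log pull-back on the new exceptional curve, and so on. Let $m_k\le1$ be the multiplicity of the strict transform of $B$ at the $k$-th point. The first four exceptional curves have coefficients at most $\frac1{200},\frac2{200},\frac4{200},\frac7{200}$. At a non-lc point the boundary has multiplicity greater than one, so $m_k>0.9$ for $k\le5$. Let $m_{ik}$ be the multiplicities of $C_i$ at these five points. By adjunction, the strict transforms satisfy $\tilde C_i^2\ge-1-\sum_km_{ik}$. Hence
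\[1-\sum_km_k^2=\tilde B^2\ge\sum_ia_i^2\tilde C_i^2\ge-\frac12-\frac12\sum_km_k .\]
So $\sum_km_k(m_k-\frac12)\le\frac32$, whereas the sum exceeds $1.8$. This proves the claim.

In general, $B=\lambda B_1+(1-\lambda)B_2$, where $B_1$ is a convex combination of members of $|H|$ and $B_2$ is as above. The members are lc, so $\mathrm c(B)\le1$.

Now let $B$ be invariant. A member $D$ with coefficient greater than $\frac12$ is invariant, hence smooth. Then (a) holds, and $\mathrm c(B+\frac12\Theta)\le\frac12\mathrm c(D+\Theta)+\frac12\mathrm c(2B-D)\le1$. If there is no such member, then $\mathrm c(\lambda B_1)\le\min(\lambda,\frac12)$, since the members meet only at the base point, and transversally. Thus $\mathrm c(B)\le\frac{401}{402}$, which gives (b).
\end{proof}

Let $C$ be the smooth projective curve $s^6=p(t)$, on which $\sigma$ acts by $s\mapsto e^{\pi\sqrt{-1}/3}s$. It has $\ell$ fixed points, which we call \emph{special}. Setting $x=1$ and using the invariants $y/s^2$ and $w/s^3$, we see that we may take
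\[X=(S\times C)/\langle\sigma\rangle .\]
This threefold is rationally connected by \cite{GHS}.

A \emph{cover model} is a smooth projective threefold $Z$ with an equivariant birational morphism $\mu:Z\to S\times C$ such that the fibers $Z_c$ of $Z\to C$ have snc support. We write $F$ for a general fiber, and $K$ for $K_{Z/C}$ minus the ramification divisor. Then
\[K\equiv-\mu^*H+\sum a(Q)\,Q,\]
where $Q$ runs over the $\mu$-exceptional prime divisors. Here $a(Q)$ is the discrepancy of $Q$ if $Q$ dominates $C$, and it is the log discrepancy with respect to $(S\times C,S\times\{c\})$ if $Q\subset Z_c$. For special $c$, let $E_c$ be the strict transform of $S\times\{c\}$. Let $\Pi_c$ be the reduced sum of the components of $Z_c$ that $\mu$ maps to fixed points of $\sigma$.

Let $A$ be an invariant, semiample and big $\QQ$-divisor on $Z$. Let $\Xi\sim_\QQ A$ be the average of the translates of a general member of a large multiple of $A$, suitably scaled. Write $\mu_*\Xi\equiv dH+\beta F$, so that $\beta\ge0$ and $d^2\ge A^2\cdot F$. Let $w(Q)$ be the order of $\mu_*\Xi$ along $Q$, and let $B_c$ be $\frac1d$ times the restriction of $\mu_*\Xi$ to $S\times\{c\}$.

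\begin{lemma}\label{NF}
In the relation
\[K+\frac1dA\equiv\sum\Big(a(Q)-\frac{w(Q)}d\Big)Q+\frac\beta dF,\]
all coefficients are non-negative, and those along each $\Pi_c$ are at least $\eps$. If $c$ is special and $B_c$ satisfies {\rm(b)}, then $a(Q)-(1+\eps)w(Q)/d$ is non-negative for all exceptional $Q\subset Z_c$, and it is at least $\eps$ along $\Pi_c$.
\end{lemma}

\begin{proof}
For general $c$, the divisor $B_c$ contains no member of $|H|$. So it has multiplicity at most one everywhere, and $(S,B_c)$ is canonical. This settles the divisors that dominate $C$. For the others, apply Lemma \ref{lct} to $B_c$ and use inversion of adjunction \cite{Kaw}: if $(S,B|_{S\times\{c\}})$ is lc for an effective $B$ on $S\times C$, then $(S\times C,B+S\times\{c\})$ is lc near that fiber. Note that $\Theta\times C$ has order at least one along each component of $\Pi_c$.
\end{proof}

The next lemma is the algebraic core of the paper.

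\begin{lemma}\label{key}
Let $c$ be special, $E=E_c$ and $\Pi=\Pi_c$. Let $M$ be an invariant big class on $Z$ with $\pos{M^2}\cdot E\le\frac{\eps^2}2\pos{M^2}\cdot F$. Put $K'=K+\eps(Z_c-\Pi)$. Then
\[\pos{(M+\delta K')^2}\cdot E\ge\pos{M^2}\cdot E\qquad\text{for}\quad0<\delta<\tfrac14\big(\pos{M^2}\cdot F\big)^{1/2}.\]
\end{lemma}

\begin{proof}
We may assume that $M$ and $\delta$ are rational and that the right hand side is positive. Apply (V3) equivariantly and perturb slightly. This gives a higher cover model with an invariant ample $\QQ$-divisor $A$ such that $M-A$ is effective and does not contain $E$, and such that $A^2\cdot E$ and $A^2\cdot F$ are as close as we like to $\pos{M^2}\cdot E$ and $\pos{M^2}\cdot F$. We rename this model $Z$. Since $K'$ pushes forward to the old $K'$, it suffices to prove that
\begin{equation}\label{goal}
\pos{(A+\delta K')^2}\cdot E\ge A^2\cdot E .
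\end{equation}
We may assume that $A^2\cdot E\le(\frac\eps{1+\eps})^2A^2\cdot F$ and $\delta<\frac{2}{5}d$. Put $K^\flat=K-\eps\Pi$, so that $K'\equiv K^\flat+\eps F$.

\emph{Step 1: reduction to a relative minimal model.} We first show that
\begin{equation}\label{full}
\pos{(A+\delta K)^2}\cdot F=\vol\big((A+\delta K)|_F\big).
\end{equation}
Both sides are unchanged by semistable reduction $f:\hat Z\to\hat C$. There, $K_{\hat Z/\hat C}$ is the pull-back of $K$ plus an effective exceptional divisor. For small $\eta>0$, the pull-back of $(A-\eta F)/\delta$ is $\QQ$-linearly equivalent to a klt boundary $B$. By weak positivity \cite[Theorem 4.13]{Cam}, the bundle $f_*\OO(m(K_{\hat Z/\hat C}+B))$ is nef for divisible $m$. Twisting back by $\eta F$ makes it globally generated for large $m$, which proves \eqref{full}.

The divisor $K'-K$ is effective and vertical, so \eqref{full} also holds for $K'$. By (V4), the left hand side of \eqref{goal} equals $\pos{(A+\delta K^\flat+bF)^2}\cdot E$ for all large $b$.

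Over $C$, we have $K^\flat\equiv K_Z+\Sigma-\eps\Pi$, where $\Sigma$ is the reduced sum of $Z_c$ and the singular fibers. Run the minimal model program with scaling for $A+\delta K^\flat$ over $C$ \cite{BCHM}. Lemma \ref{NF} shows that, over $C$,
\begin{equation}\label{eff}
A+\delta K^\flat\equiv(1-\delta/d)A+(\text{an effective divisor not containing }E).
\end{equation}
So the program ends with a $\QQ$-factorial dlt model $Z^+$ on which this divisor is relatively semiample, and $E$ has a normal strict transform $E^+$. We keep the names of the other divisors on $Z^+$. Let $P=(A+\delta K^\flat)|_{E^+}$. Then $P$ is nef, $P^2$ is the left hand side of \eqref{goal}, and $P^2>0$ by \eqref{eff}.

Let $\Xi^\circ$ be the strict transform on $E^+$ of the general curve $\Xi|_E$. Then $\Xi|_{E^+}\ge\Xi^\circ$, and the Hodge index theorem gives $(P\cdot\Xi^\circ)^2\ge P^2\,(A^2\cdot E)$. Hence it is enough to show that
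\begin{equation}\label{goal2}
P^2\ge P\cdot\Xi^\circ .
\end{equation}
We treat the two cases of Lemma \ref{lct} for $B_c$ separately.

\emph{Step 2: case {\rm(a)}.} The curve $D$ is smooth. So the $2$-form on $S$ with a simple pole along $D$ has no other pole on any normal birational model of $S$. If $D$ does not appear as a curve on $E^+$, then $K_{E^+}$ is effective. By adjunction, $K^\flat|_{E^+}\equiv K_{E^+}+\mathrm{Diff}$ with $\mathrm{Diff}\ge0$, and \eqref{goal2} follows.

Suppose that $D$ appears as a curve $D^+\subset E^+$. We claim that $Z^+\dashrightarrow S\times C$ is a morphism at the generic point of $D^+$. On a common resolution, the fiber over a general point of $D^+$ is a point or a connected union of rational curves, because $Z^+$ is klt. These curves lie in components of the fiber over $c$ other than $E$. Their images therefore lie in a fixed finite union of curves in $S$. The image of the fiber contains a general point of the elliptic curve $D$, which lies on no rational curve of that union. So the image is a point, and the claim follows.

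Thus every divisor through $D^+$ has an image containing $D$, and no component of $\Pi$ passes through $D^+$. There are two possibilities.
\begin{itemize}
\item Another component of the fiber passes through $D^+$. It has coefficient one in the boundary, so $\mathrm{Diff}\ge D^+$. Then $K^\flat|_{E^+}$ is numerically equivalent to an effective divisor.
\item No other component does. Then no exceptional divisor passes through $D^+$, so the morphism is an isomorphism at its generic point. Hence $\Xi|_{E^+}\ge\Xi^\circ+\frac d2D^+$, while $K^\flat|_{E^+}+D^+$ is numerically equivalent to an effective divisor.
\end{itemize}
As $\delta<d/2$, in both cases $P-\Xi^\circ$ is numerically equivalent to an effective divisor. This gives \eqref{goal2}.

\emph{Step 3: case {\rm(b)}.} Let $A'=A+\sum_{Q\subset Z_c}w(Q)Q$. A section of $mA$ on the generic fiber which is regular along $E$ descends to $S\times C$ near $S\times\{c\}$. So it extends to a section of $mA'$ near $Z_c$. Consequently $\vol(A'|_{E^+})\ge A^2\cdot F$, and
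\[P\cdot A'\ge\big(P^2\,(A^2\cdot F)\big)^{1/2}.\]
By Lemma \ref{NF}, near $Z_c$ the divisor $dK^\flat+(1+\eps)A-\eps A'$ is numerically equivalent over $C$ to an effective divisor not containing $E$. Intersect it with $P$ and use $P\cdot A=P^2-\delta P\cdot K^\flat$. This gives
\[\big(d-(1+\eps)\delta\big)\,P\cdot K^\flat\ge\eps\big(P^2\,(A^2\cdot F)\big)^{1/2}-(1+\eps)P^2 .\]
If the right hand side is negative, then $P^2>(\frac\eps{1+\eps})^2A^2\cdot F\ge A^2\cdot E$, which is \eqref{goal}. Otherwise $P\cdot K^\flat\ge0$, so $P^2\ge P\cdot A\ge P\cdot\Xi^\circ$.
\end{proof}

\section{Proof of Theorem \ref{mthm}}\label{sec_proof}
Suppose that $Y'$ is bimeromorphic to $X$ and has a K\"ahler metric $\omega'$ of semi-positive holomorphic sectional curvature. Being K\"ahler and Moishezon, $Y'$ is projective. Choose a smooth projective $Y$ with birational morphisms to $Y'$ and $X$ such that the fibers of $\pi:Y\to\PP^1$ have snc support.

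\subsection*{Step 1: a metric on $Y$}
Embed $Y$ in a projective space and put $\omega_\epsilon=\omega'+\epsilon\,\omega_{FS}$ on $Y$. This metric is induced from a product of semi-positive holomorphic sectional curvature. Let $S_\epsilon$ be the double trace of the ambient curvature tensor over $T_Y$. By the Gauss equation, $\kappa(\omega_\epsilon)\le C\,(S_\epsilon-\Scal(\omega_\epsilon))$ for an absolute constant $C$.

The total scalar curvature of $\omega_\epsilon$ is cohomological, and it converges to that of $\omega'$. So does $\int S_\epsilon\,\omega_\epsilon^3$, by dominated convergence. Indeed, the contribution of $Y'$ to $S_\epsilon$ is bounded and tends to $\Scal(\omega')$ almost everywhere. The contribution of the projective space is at most a constant times
\[\int(\epsilon\tr_{\omega_\epsilon}\omega_{FS})\;\omega_{FS}\wedge\omega_\epsilon^2,\]
where the first factor is at most $3$ and tends to zero almost everywhere.

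Hence $d(\omega_\epsilon)\to0$, while the volume of a fiber has a positive limit. As $h^{2,0}(Y)=0$, a further perturbation gives an ample $\QQ$-divisor $L$ and a K\"ahler metric $\omega\in c_1(L)$ with
\[3\,d(\omega)\le V:=L^2\cdot F .\]
We have $N\cdot L^2=2V-R\cdot L^2\le2V$. Lemma \ref{horizontal}, Berger's formula and Theorem \ref{ineq} give, for all effective vertical $G$,
\begin{equation}\label{down}
R\cdot L^2\le3V,\qquad K\cdot L^2\le3V,\qquad\int_0^1K\cdot\big(L^2-\pos{(L-\lambda G)^2}\big)\,d\lambda\le3V .
\end{equation}

\subsection*{Step 2: passing to the cover}
Let $Z$ be a cover model that resolves the normalization of $Y\times_{\PP^1}C$, and let $\rho:Z\to Y$ be the induced map of degree six. We keep the name $L$ for $\rho^*L$, and we rescale so that $\mu_*L\equiv H+\beta F$. On $Z$ we still have $L^2\cdot F=V$.

Up to $\rho$-exceptional divisors, $K$ is the pull-back of the divisor $K$ on $Y$, and $E_c$ is the pull-back of its image. By (V1), (V2) and \eqref{down}, we therefore have on $Z$
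\begin{equation}\label{up}
K\cdot L^2\le18V,\qquad\int_0^1K\cdot\Big(L^2-\big\langle(L-\lambda\textstyle\sum_cT_cE_c)^2\big\rangle\Big)\,d\lambda\le18V
\end{equation}
for all $T_c\ge0$, where $c$ runs over the special points. Also $L^2\cdot E_c>0$.

Consider a component of multiplicity one in the fiber of $\pi$ over a root of $p$. The map $\rho$ is totally ramified along it. So $\sigma$ fixes its preimage pointwise, and this preimage is a component of $\Pi_c$ of multiplicity one. A component of multiplicity $m\ge2$ has coefficient at least $m/2$ in $R$. Thus
\begin{equation}\label{nc}
n_c:=(Z_c-\Pi_c)\cdot L^2\quad\text{satisfies}\quad\sum_cn_c\le6V .
\end{equation}
Put $\eps_1=\eps^2/4$ and $\eta=\eps_1/12$. Call $c$ \emph{good} if $n_c\le\eta V$. At least $\ell/2$ special points are good.

\subsection*{Step 3: the base is large}
For good $c$ and $t\ge0$, let
\[m_c(t)=\big\langle(L+t(Z_c-E_c))^2\big\rangle\cdot E_c .\]
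By (V4), $m_c(t)=\pos{(L-tE_c+bF)^2}\cdot E_c$ for all $b\ge t$. The restricted volumes on the other components of $Z_c$ do not increase with $t$. So $m_c$ is non-decreasing, $\sqrt{m_c}$ is concave, and $0<m_c(0)\le\eta V$.

Suppose that $m_c(t_c)\le\eps_1V$ for all good $c$, and let $D=L+\sum t_c(Z_c-E_c)$. By (V1) and (V2), the derivative of $\vol(D)$ in $t_c$ is at least $3(V-m_c(t_c))$. Hence $\vol(D)\ge3(1-\eps_1)V\sum t_c$. On the other hand, $\mu_*D\equiv H+\beta F$, so $D-\beta F$ is not big. Since $\pos{(D-zF)^2}\cdot F\le V$ for all $z$, we get $\vol(D)\le3\beta V$.

In particular, there are numbers $T_c$ with $m_c(T_c)=\eps_1V$, and $\sum_{c\text{ good}}T_c\le2\beta$. Now apply Lemma \ref{NF} to $L$ and intersect with $L^2$. With \eqref{nc} this gives
\[K\cdot L^2+L^3\ge\eps(\ell-6)V+\beta V .\]
By \eqref{up}, $L^3\ge\beta V$, and therefore $\sum_{c\text{ good}}T_c\le2L^3/V$.

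Let $I$ be a set of $n_0=5\cdot10^{11}$ good points with the smallest values of $T_c$. Then $z:=\sum_{c\in I}T_c\le4n_0L^3/(\ell V)$. The class $L-z'F$ is big for $z'<L^3/(3V)$. By the concavity in (V2), $L-zF$ is big and
\begin{equation}\label{loss}
\pos{(L-zF)^2}\cdot F\ge\Big(1-\frac{12n_0}\ell\Big)^2V\ge(1-\eta)V .
\end{equation}

\subsection*{Step 4: the contradiction}
Consider the classes $M=L-\sum_{c\in I}t_cE_c$ with $0\le t_c\le T_c$. They are invariant and big, and $\pos{M^2}\cdot F\ge(1-\eta)V$ by \eqref{loss}. Compare $M$ with $L-t_cE_c+t_cF$. By (V2), the restricted volume of $M$ on each component of $Z_c$ is at most that of the latter class. Since the weighted sums over $Z_c$ differ by at most $\eta V$, we obtain
\begin{equation}\label{sandwich}
m_c(t_c)-\eta V\le\pos{M^2}\cdot E_c\le m_c(t_c)\le\eps_1V .
\end{equation}
So Lemma \ref{key} applies to all these classes, with one range of $\delta$.

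Let $M_0$ be such a class with $t_c=0$, and let $M_1=M_0-tE_c$ with $t\le T_c$. Integrating Lemma \ref{key} along the segment from $M_0$ to $M_1$ and using (V1), we find
\[\vol(M_0+\delta K')-\vol(M_1+\delta K')\ge\vol(M_0)-\vol(M_1)\]
for small $\delta>0$. Differentiating at $\delta=0$ gives $K'\cdot(\pos{M_0^2}-\pos{M_1^2})\ge0$. Recall that $K'=K+\eps(Z_c-\Pi_c)$ and that $Z_c-\Pi_c\ge E_c$. By (V2), $(Z_c-\Pi_c)\cdot\pos{M_0^2}\le n_c$. Together with \eqref{sandwich}, this yields
\[K\cdot\big(\pos{M_0^2}-\pos{M_1^2}\big)\ge\eps\big(\pos{M_1^2}\cdot E_c-n_c\big)\ge\eps\big(m_c(t)-2\eta V\big).\]

For $0\le\lambda\le1$, concavity gives $m_c(\lambda T_c)\ge\lambda^2\eps_1V$. Subtracting the divisors $\lambda T_cE_c$ from $L$ one at a time, we arrive at
\[K\cdot\Big(L^2-\big\langle(L-\lambda\textstyle\sum_{c\in I}T_cE_c)^2\big\rangle\Big)\ge n_0\,\eps\,(\lambda^2\eps_1-2\eta)\,V .\]
The integral of the right hand side over $[0,1]$ is $n_0\eps^3V/24>20V$. This contradicts \eqref{up}. \qed

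\section{Remarks on what remains open}\label{sec_rem}
\begin{remark}
The proof uses the curvature only through the inequality $3d(\omega)\le V$. So no smooth model of $X$ has a sequence of K\"ahler metrics for which the negative part of the holomorphic sectional curvature tends to zero in $L^1$ relative to the volume of a fiber. We have made no attempt to optimize the bound on $\ell$.
\end{remark}

\begin{remark}
Theorem \ref{mthm} does not decide Yau's question whether positive holomorphic sectional curvature implies unirationality, and we do not know whether $X$ is unirational. The argument also does not apply to conic bundles, whose degenerate fibers can be taken reduced and log canonical in codimension one. It would be interesting to know whether any irrational threefold carries a K\"ahler metric of positive holomorphic sectional curvature.
\end{remark}

\begin{thebibliography}{99}
\bibitem{BB} R. Berman and B. Berndtsson, \emph{Convexity of the K-energy on the space of K\"ahler metrics and uniqueness of extremal metrics}, J. Amer. Math. Soc. 30 (2017).
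\bibitem{BCHM} C. Birkar, P. Cascini, C. Hacon and J. McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. 23 (2010).
\bibitem{Bou} S. Boucksom, \emph{Monge-Amp\`ere equations on complex manifolds with boundary}, Lecture Notes in Math. 2038, Springer, 2012.
\bibitem{BFJ} S. Boucksom, C. Favre and M. Jonsson, \emph{Differentiability of volumes of divisors and a problem of Teissier}, J. Algebraic Geom. 18 (2009).
\bibitem{Cam} F. Campana, \emph{Orbifolds, special varieties and classification theory}, Ann. Inst. Fourier 54 (2004).
\bibitem{CH} A. Chaturvedi and G. Heier, \emph{Hermitian metrics of positive holomorphic sectional curvature on fibrations}, arXiv:1707.03425.
\bibitem{Che} I. Cheltsov, \emph{Log canonical thresholds of del Pezzo surfaces}, Geom. Funct. Anal. 18 (2008).
\bibitem{Chen} X. X. Chen, \emph{The space of K\"ahler metrics}, J. Differential Geom. 56 (2000).
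\bibitem{ELMNP} L. Ein, R. Lazarsfeld, M. Musta\c t\u a, M. Nakamaye and M. Popa, \emph{Restricted volumes and base loci of linear series}, Amer. J. Math. 131 (2009).
\bibitem{GHS} T. Graber, J. Harris and J. Starr, \emph{Families of rationally connected varieties}, J. Amer. Math. Soc. 16 (2003).
\bibitem{HW} G. Heier and B. Wong, \emph{On projective K\"ahler manifolds of partially positive curvature and rational connectedness}, arXiv:1509.02149.
\bibitem{Hitchin} N. Hitchin, \emph{On the curvature of rational surfaces}, Proc. Sympos. Pure Math. 27, Part 2, 1975.
\bibitem{Kaw} M. Kawakita, \emph{Inversion of adjunction on log canonicity}, Invent. Math. 167 (2007).
\bibitem{KM} J. Koll\'ar and S. Mori, \emph{Birational geometry of algebraic varieties}, Cambridge University Press, 1998.
\bibitem{Lee} Lee, preprint, hexagonmath.org/2612.03678v1, as reported in \cite{Zhang}.
\bibitem{Li} C. Li, \emph{K-stability and Fujita approximation}, in: Birational Geometry, K\"ahler-Einstein Metrics and Degenerations, Springer, 2023.
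\bibitem{LX} C. Li and C. Xu, \emph{Special test configuration and K-stability of Fano varieties}, Ann. of Math. 180 (2014).
\bibitem{Mag} G. Magn\'usson, \emph{Degenerate Hermitian geometry and curvatures of holomorphic fibrations}, arXiv:2210.01885.
\bibitem{Pu} A. Pukhlikov, \emph{Birational automorphisms of algebraic threefolds with a pencil of del Pezzo surfaces}, Izv. Math. 62 (1998).
\bibitem{SW} Z. Sha and J. Wang, \emph{Uniruledness and the sign of total scalar curvature}, arXiv:2609.26640.
\bibitem{Yang} X. Yang, \emph{RC-positivity, rational connectedness and Yau's conjecture}, Camb. J. Math. 6 (2018).
\bibitem{Yau} S.-T. Yau, \emph{Open problems in geometry}, Proc. Sympos. Pure Math. 54, Part 1, 1993.
\bibitem{Zhang} S. Zhang, \emph{Positive holomorphic sectional curvature on rational surfaces}, arXiv:2606.23333.
\bibitem{ZZ} S. Zhang and X. Zhang, \emph{On the structure of compact K\"ahler manifolds with nonnegative holomorphic sectional curvature}, arXiv:2311.18779.
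\end{thebibliography}

\end{document}
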